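# Finite-strain plasticity without gradient regularization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence of quasistatic evolutions for multiplicative finite-strain plasticity in dimension $d\ge2$, with no higher gradients, nonlocal terms or compatibility constraint. For viscoplasticity we obtain global solutions with large data, for three classes of materials. For rate-independent plasticity we obtain energetic solutions for small loads and strong hardening. Following Grandi and Stefanelli, we take the plastic metric $P^\top P$ as the internal variable.

## 1. The problem and previous results

In finite plasticity one writes $\nabla y=F_eP$ with $\det P=1$. The product $\nabla yP^{-1}$ does not pass to weak limits, and the energy gives no compactness for $P$. It is a long-standing problem to construct evolutions in dimension $d\ge2$ without adding a compactifying term. To my knowledge, the best previous results are the following.

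* **Viscoplasticity.** Mielke, Rossi and Savaré [14] prove global existence with an energy term $|\nabla P|^r$, $r>d$. Their solutions satisfy an energy-dissipation inequality. They obtain the flow rule and the energy balance after also adding an energy $\widetilde W(\nabla y)$ of higher growth. Röger and Schweizer [17] use an energy containing $\operatorname{curl}P$.
* **Rate-independent plasticity.** Energetic solutions exist with a term in $\nabla P$ (Mainik and Mielke [12]) or in $\nabla(P^\top P)$ (Grandi and Stefanelli [9]). Mielke and Stefanelli [15] linearize energetic solutions of the unregularized model, whose existence was unknown.
* **No gradient term.** Time-incremental problems are solvable for special models [13], but can lack minimizers [5]. Under the constraint $\operatorname{curl}P=0$, Kružík, Melching and Stefanelli [10] construct semistable evolutions with an energy inequality. For related models with regular flow rules, short-time existence is due to Neff [16] and to Abels, Blawid and Dolzmann [1].

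**What is new.** Theorem 1 appears to be the first global, large-data existence theorem for multidimensional finite-strain viscoplasticity without a compactifying term. It gives the pointwise flow rule and the exact energy balance, and it needs no hardening. Theorem 2 appears to give the first multidimensional energetic solutions of the unregularized rate-independent model.

**What is not proved.** Theorem 1 requires either a bounded plastic rate or limited extensibility. To allow $W\to\infty$ as $\det\nabla y\to0$, it requires limited extensibility or, as in [14], an extra energy in $\nabla y$. The rate-independent problem with large loads or weak hardening remains open.

**Method.** The idea of [9] is that plastic-rotation indifference reduces the model to $G=P^\top P$, with dissipation given by an invariant metric. The viscous flow rule is then a radial gradient flow on a symmetric space. We measure the oscillation of approximate solutions by a variance in this metric and prove a Gronwall inequality for it. The geometry gives a bound on $G$ without hardening (Lemma 3), and a one-sided Lipschitz bound that survives unbounded stress (Lemma 4).

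Propagating compactness by a Gronwall inequality is an idea from fluid mechanics; see [11]. Section 6 adapts the energy-dissipation argument of [14]. Section 7 uses a device from [4].

## 2. Results

### The plastic metric

Let $\mathbb M$ be the manifold of symmetric positive definite $d\times d$ matrices with determinant 1. Let $\mathrm{Sym}_0$ denote the symmetric traceless matrices. Tangent vectors at $G=P^\top P$ have the form $2P^\top DP$ with $D\in\mathrm{Sym}_0$, and we give such a vector the length $|D|$.

This makes $\mathbb M=SL(d)/SO(d)$ a Cartan–Hadamard manifold, with geodesics $s\mapsto P^\top e^{2sD}P$. Write $\mathsf d$ for its distance. The function $\psi=\frac12\mathsf d^2$ is smooth. If $\gamma:[0,1]\to\mathbb M$ is the geodesic from $a$ to $b$, then
$$\nabla_1\psi(a,b)=-\gamma'(0),\qquad \nabla_1\psi(b,a)=\gamma'(1).\tag{1}$$
Gradients, Hessians and scalar products on $\mathbb M$ are Riemannian.

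Let $W(F,G)$ be the energy density. Let $\rho:[0,\infty)\to[0,\infty)$ be nondecreasing and locally Lipschitz, with $\rho(0)=0$. Put
$$X=-\nabla_GW,\qquad \Phi(X)=\rho(|X|)\frac{X}{|X|},\qquad f(F,G)=\Phi(X(F,G)).$$
The classical flow rule is $\dot PP^{-1}=\Phi(\Sigma)$, where $\Sigma=-\operatorname{dev}(\partial_PW\,P^\top)$ is the driving Mandel stress. Since $X=2P^\top\Sigma P$, it implies $\dot G=f(\nabla y,G)$. Conversely, $P$ is recovered from $G$ through the linear equation $\dot P=\frac12PG^{-1}\dot G$.

### Viscoplasticity

Write $\langle F\rangle=(1+|F|^2)^{1/2}$ and fix $2\le p\le q$. Assume
$$W(F,G)=W_0(F)+V(F,G),$$
where $V$ is $C^2$ and $W_0:\mathbb R^{d\times d}\to(-\infty,\infty]$ is lower semicontinuous and bounded below. For $G$ in any compact set, with constants $C,c>0$ depending on that set, assume:

**(H1)** $|V|+|\nabla_GV|+|\nabla_G^2V|+\langle F\rangle|D_F\nabla_GV|\le C\langle F\rangle^p$.

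**(H2)** $W-c\langle F\rangle^q$ is bounded below. It is quasiconvex in $F$ in case (A) below, and polyconvex in cases (B) and (C).

Here polyconvex means equal to a lower semicontinuous function of the minors of $F$ and of $G$ that is bounded below and convex in the minors. Finally, assume one of the following.

* **(A) Standard growth.** $p=q$, $W_0$ is continuous, $W_0\le C\langle F\rangle^q$, and $\rho$ is bounded and Lipschitz.
* **(B) Limited extensibility, arbitrary $\rho$.** $q>d$, $q\ge2p$, and for some $L$ we have $W_0(F)=\infty$ when $|F|>L$. On $\{|F|\le L\}\times\mathbb M$, the function $V$ is nonnegative, is geodesically convex in $G$, and satisfies $|\nabla_GV|\le C(1+V)$.
* **(C) No upper bound on $W_0$, unlimited extensibility.** $q>d$, $q\ge2p$, and $\rho(s)$ and $(1+s)\rho'(s)$ are bounded. For $G$ in compact sets, $|\nabla^2_GV-a\,\mathrm{Id}|\le C(1+|\nabla_GV|)$ for some scalar $a(F,G)\ge0$.

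Let $\Omega$ be a bounded Lipschitz domain, and let $\Gamma_D\subset\partial\Omega$ have positive surface measure. Fix $y_D\in W^{1,q}(\Omega;\mathbb R^d)$ with $\int W_0(\nabla y_D)<\infty$, and set
$$\mathcal Y=\{y\in W^{1,q}:y=y_D\text{ on }\Gamma_D\}.$$
In (B) and (C) one may replace $\mathcal Y$ by any weakly sequentially closed subset containing $y_D$, for instance to impose the Ciarlet–Nečas injectivity condition. For $\ell\in C^1([0,T];(W^{1,q})^*)$ put
$$E(t,y,G)=\int_\Omega W(\nabla y,G)\,dx-\langle\ell(t),y\rangle .$$

**Theorem 1.** *Assume (H1), (H2) and one of (A), (B), (C). Let $T>0$, and let $G_0:\Omega\to\mathbb M$ be measurable and bounded. There are bounded measurable maps $y:[0,T]\to\mathcal Y$ and $G:[0,T]\times\Omega\to\mathbb M$, with $G(0)=G_0$ and $G$ Lipschitz in $t$ uniformly in $x$, such that:*

1. *$y(t)$ minimizes $E(t,\cdot,G(t))$ on $\mathcal Y$ for every $t$;*
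2. *$\dot G=f(\nabla y,G)$ almost everywhere;*
3. *for every $t$,*
$$E(t,y(t),G(t))+\int_0^t\!\!\int_\Omega\rho(|X|)|X|=E(0,y(0),G_0)-\int_0^t\langle\dot\ell,y\rangle .$$

**Examples** ($d=3$). Let $I_1=|F_e|^2$ and $I_2=|\operatorname{cof}F_e|^2$. Let $w:\mathbb R\to[0,\infty]$ be convex and lower semicontinuous, possibly infinite on $(-\infty,0]$. Take $H\in C^2(\mathbb M)$, $\mu,\mu'>0$ and $b,h,\kappa\ge0$.

* (A) covers $W=\mu I_1+\mu'I_1^3+bI_2+\kappa(\det F_e-J_0)^2+H(G)$, with $p=q=6$.
* (B) covers $W=\mu I_1+bI_2+w(\det F_e)+h\operatorname{tr}G$, together with the constraint $|F|\le L$ or a Gent term $-\log(1-|F|^2/L^2)$. The Perzyna, Norton and Maxwell laws $\rho=c(s-s_0)_+^m$, with $m\ge1$ and $s_0\ge0$, are all allowed.
* (C) covers $W=\mu I_1+w(\det F_e)+H(G)+\mu'|F|^4$, with $p=2$, $q=4$ and $\mu'$ arbitrarily small.

In (A) and (C) one may use the Bodner–Partom law $\rho=c\,e^{-(s_0/s)^2}$, or a Perzyna law capped at any level.

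To check the examples, note that $\det F_e=\det F$. The terms convex in $F$ have total Hessian at least $c\langle F\rangle^{q-2}$ (on $|F|\le L$ in (B)), which gives (H2). Along a geodesic, $I_1$, $I_2$ and $\operatorname{tr}G$ are nonnegative combinations of the functions $e^{\pm2s\lambda_i(D)}$. This gives the convexity and the stress bound in (B). With $C_e=F_e^\top F_e$, the first two derivatives of $I_1$ along the geodesic are
$$-2\operatorname{dev}C_e:D\qquad\text{and}\qquad \tfrac43I_1|D|^2+4\operatorname{dev}C_e:D^2 .$$
This gives the Hessian condition in (C).

### Rate-independent plasticity

Now let $\Omega$ be bounded and smooth. Let $W_e:\mathbb R^{d\times d}\to[0,\infty]$ be Borel, frame-indifferent, isotropic and smooth near $I$, with
$$W_e(I)=0,\qquad W_e\ge c\operatorname{dist}^2(\cdot,SO(d)).$$
It may be infinite for $\det F\le0$. Let $0<\alpha<1$, and let $g\in C^1([0,T];C^\alpha(\overline\Omega;\mathbb R^{d\times d}))$ with $g(0)=0$. Put
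$$W=W_e(FG^{-1/2})+\tfrac h2\mathsf d(G,I)^2,\qquad E_\varepsilon(t,y,G)=\int_\Omega\big(W(\nabla y,G)-\varepsilon g(t):\nabla y\big).$$
A state consists of $y\in\mathrm{id}+H_0^1$ and a measurable $G:\Omega\to K_0$, where $K_0$ is a fixed compact neighbourhood of $I$ in $\mathbb M$. The yield stress is $\varepsilon$. This scaling and the compact constraint are those of the linearization theory in [9, 15].

**Theorem 2.** *There is $h_0=h_0(\Omega,W_e,g,\alpha)$ such that the following holds for $h\ge h_0$ and all sufficiently small $\varepsilon>0$, depending on $h$. There is an evolution $(y,G)$ starting at $(\mathrm{id},I)$, with $\nabla y,G\in L^\infty(0,T;C^\alpha)\cap H^1(0,T;L^2)$, that is an energetic solution. That is, for every $t$ and every state $(\hat y,\hat G)$,*
$$E_\varepsilon(t,y(t),G(t))\le E_\varepsilon(t,\hat y,\hat G)+\varepsilon\int_\Omega\mathsf d(G(t),\hat G),\tag{S}$$
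$$E_\varepsilon(t,y(t),G(t))+\varepsilon\int_0^t\!\!\int_\Omega|\dot G|=-\varepsilon\int_0^t\!\!\int_\Omega\dot g:\nabla y.\tag{E}$$

Sections 3–6 prove Theorem 1. Section 7 proves Theorem 2.

## 3. Estimates at a material point

Let $\mathcal F=\{|F|\le L\}$ in case (B), and $\mathcal F=\mathbb R^{d\times d}$ otherwise.

**Lemma 3.** *There is a set $K=\{G\in\mathbb M:\operatorname{tr}G\le R_0\}$ with the following property. For every piecewise constant $F:[0,T]\to\mathcal F$, the solution of $\dot G=f(F(t),G)$ starting in the range of $G_0$ exists on $[0,T]$ and stays in $K$. Moreover, $|f|$ is bounded on $\mathcal F\times K$ by a constant $v_*$.*

*Proof.* In (A) and (C), $f$ is bounded and $\mathbb M$ is complete. In (B), (1) and geodesic convexity give
$$\frac d{dt}\psi(G,I)\le\frac{\rho(|X|)}{|X|}\big(V(F,I)-V(F,G)\big).$$
The right side is positive only if $0\le V(F,G)\le V(F,I)\le C$. In that case $|X|\le C$, so the right side is at most $C$. Thus $G$ stays in a fixed compact set. Finally, $\mathcal F\times K$ is compact in (B). ∎

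The set $K$ is compact and geodesically convex. Constants may now depend on $K$. Put
$$e(F',F)=(\langle F\rangle+\langle F'\rangle)^{q-2}|F'-F|^2\ \ge\ |F'-F|^q .$$
In case (A) set $\Lambda(F)=\langle F\rangle^q$ and $\iota=1$. In (B) and (C) set $\Lambda=1$ and $\iota=0$.

**Lemma 4.** *Let $F,F'\in\mathcal F$, $a,b\in K$, $0\le s\le\operatorname{diam}K$ and $\theta>0$. With $e=e(F',F)$,*
$$\nabla_1\psi(a,b)\cdot f(F,a)+\nabla_1\psi(b,a)\cdot f(F,b)\le C\Lambda(F)\psi(a,b),\tag{2}$$
$$s\,|f(F',a)-f(F,a)|\le C\big(e+\Lambda(F)s^2\big),\tag{3}$$
$$|V(F',a)-V(F,a)-V(F',b)+V(F,b)|\le\theta e+C_\theta(\Lambda(F)+\iota e)\,\mathsf d(a,b)^2.\tag{4}$$

*Proof.* In all cases $\Phi$ is Lipschitz on the relevant range of $X$. Use a parallel orthonormal frame along the geodesic $\gamma$ from $a$ to $b$. In this frame $\gamma'$ is a constant vector $v$, and $X(r)=X(F,\gamma(r))$ satisfies $X'=-\nabla_G^2V\,v$. By (1), the left side of (2) equals
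$$v\cdot\big(\Phi(X(1))-\Phi(X(0))\big).$$
In (A) and (B), (2) now follows from (H1).

In (C), $D\Phi(X)$ is symmetric with eigenvalues $\rho'(|X|)$ and $\rho(|X|)/|X|$. Hence $0\le D\Phi(X)\le C/(1+|X|)$. These bounds persist under mollification, so we may assume that $\Phi$ is smooth. Write $\nabla_G^2V$ as a nonnegative multiple of the identity plus a remainder $B$ with $|B|\le C(1+|X|)$. The first part contributes a nonpositive term. So the expression is at most
$$\int_0^1|D\Phi(X)|\,|B|\,|v|^2\,dr\le C|v|^2 .$$

For (3) and (4), let $\sigma=\langle F\rangle+\langle F'\rangle$. By (H1), both left sides are at most $C\sigma^{p-1}|F'-F|\,s$, where $s=\mathsf d(a,b)$ in (4). By Young's inequality this is at most $\theta e+C_\theta\sigma^{2p-q}s^2$. In (B) and (C), $\sigma^{2p-q}\le1$. In (A), $\sigma^{2p-q}=\sigma^q\le C(\langle F\rangle^q+e)$. ∎

## 4. Oscillations of minimizers

Let $\mathcal K$ be the set of measurable maps $\Omega\to K$. A *weight* is any nonnegative $\phi\in L^\infty(\Omega)$ in case (A), and is $\phi\equiv1$ in (B) and (C). When $y_n\rightharpoonup y$ in $W^{1,q}$, write $F_n=\nabla y_n$, $F=\nabla y$ and $e_n=e(F_n,F)$.

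We use two classical weak lower semicontinuity theorems in $W^{1,q}$. The first covers nonnegative quasiconvex Carathéodory integrands of $q$-growth [2]. The second covers nonnegative polyconvex normal integrands when $q>d$ [3]. Apply them to $\phi\,(W(\cdot,\bar G)-c\langle\cdot\rangle^q+C)$, and use the elementary inequality
$$\langle F'\rangle^q\ge\langle F\rangle^q+q\langle F\rangle^{q-2}F:(F'-F)+c_q\,e(F',F).$$
If $y_n\rightharpoonup y$ and $\int W_0(F_n)$ is bounded, we obtain
$$\liminf_n\int\phi\,\big[W(F_n,\bar G)-W(F,\bar G)-c_0e_n\big]\ge0\tag{5}$$
for every $\bar G\in\mathcal K$ and every weight, with a fixed $c_0>0$.

By the direct method, the set $\mathcal A(t,G)$ of minimizers of $E(t,\cdot,G)$ is nonempty for $G\in\mathcal K$. Denote the minimum by $m(t,G)$. Comparison with $y_D$ bounds $\|y\|_{W^{1,q}}$ and $\int W_0(\nabla y)$ uniformly over all these minimizers.

**Lemma 5.** *In case (A), the functions $|\nabla y|^q$, for $y\in\mathcal A(t,G)$, $t\in[0,T]$ and $G\in\mathcal K$, are equi-integrable. In all cases, if $y_n\in\mathcal A(t_n,G_n)$ and $y_n\rightharpoonup y$, then for every weight*
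$$\limsup_n\int\phi\,\big[W(F_n,G_n)-W(F,G_n)\big]\le0.\tag{6}$$

*Proof.* Since $\ell([0,T])$ is compact, $\langle\ell(t_n),u_n\rangle\to0$ whenever $u_n\rightharpoonup0$. For $\phi=1$, (6) follows by comparing $y_n$ with $y$. Now assume (A).

Take any sequence of minimizers, and pass to a subsequence with $y_n\rightharpoonup y$. The decomposition lemma [6, Lemma 1.2] gives a further subsequence and $z_n\in W^{1,q}$ with $|\{z_n\ne y_n\}|\to0$ and $|\nabla z_n|^q$ equi-integrable. By Poincaré's inequality $z_n$ is bounded, so $z_n\rightharpoonup y$.

Choose $\zeta_n\in C_c^\infty(\Omega;[0,1])$ with $|\{\zeta_n<1\}|\to0$ and $\|\nabla\zeta_n\|_\infty\|z_n-y\|_{L^q}\to0$. Replacing $z_n$ by $y+\zeta_n(z_n-y)$ preserves the above properties and gives $z_n\in\mathcal Y$. With $B_n=\{z_n\ne y_n\}$, minimality yields
$$\int_{B_n}W(F_n,G_n)\le\int_{B_n}W(\nabla z_n,G_n)+o(1)=o(1).$$
Thus $\int_{B_n}|F_n|^q\to0$. Every sequence of minimizers therefore has a subsequence with $|F_n|^q$ equi-integrable, which proves the first claim.

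Next let $B\subset\Omega$ be a ball and $\zeta\in C_c^\infty(B;[0,1])$. Compare $y_n$ with $y_n+\zeta(y-y_n)$. Since $y_n\to y$ in $L^q$,
$$\int_B\big[W(F_n,G_n)-W(F,G_n)\big]\le C\int_{B\cap\{\zeta<1\}}\big(\langle F_n\rangle^q+\langle F\rangle^q\big)+o(1).$$
The last integral is uniformly small when $|B\cap\{\zeta<1\}|$ is small. So every weak $L^1$ cluster point of the equi-integrable sequence $W(F_n,G_n)-W(F,G_n)$ is nonpositive. This gives (6). ∎

**Lemma 6.** *There are $\eta,C>0$ with the following property. Let $G_n,\bar G\in\mathcal K$ satisfy $|\{\mathsf d(G_n,\bar G)>\eta\}|\to0$. If $y_n\in\mathcal A(t_n,G_n)$ and $y_n\rightharpoonup y$, then for every weight*
$$\limsup_n\int\phi\,e_n\le C\limsup_n\int\phi\,\Lambda(F)\,\mathsf d(G_n,\bar G)^2 .$$

*Proof.* Subtract (5) from (6). The terms with $W_0$ cancel, leaving $\limsup_n\int\phi(c_0e_n-J_n)\le0$, where
$$J_n=V(F_n,\bar G)-V(F,\bar G)-V(F_n,G_n)+V(F,G_n).$$
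Apply (4) with $\theta=c_0/2$, and choose $\eta$ with $C_\theta\eta^2\le c_0/4$. Then
$$J_n\le\tfrac34c_0e_n+C\Lambda(F)\,\mathsf d(G_n,\bar G)^2+C\iota\,e_n1_{\{\mathsf d(G_n,\bar G)>\eta\}}.$$
The last term is present only in case (A), where it tends to zero in $L^1$ by equi-integrability. ∎

**Corollary 7.** *Let $t_n\to t$, let $G_n\to G$ in measure in $\mathcal K$, and let $y_n\in\mathcal A(t_n,G_n)$. Then a subsequence of $y_n$ converges strongly in $W^{1,q}$ to some $y\in\mathcal A(t,G)$. Moreover $m(t_n,G_n)\to m(t,G)$.*

*Proof.* Lemma 6 with $\bar G=G$ turns weak convergence into strong convergence. For every $\hat y\in\mathcal Y$ of finite energy, Fatou's lemma and dominated convergence give
$$E(t,y,G)\le\liminf_n m(t_n,G_n)\le\limsup_n m(t_n,G_n)\le\lim_nE(t_n,\hat y,G_n)=E(t,\hat y,G).$$
Both claims follow. ∎

## 5. The plastic metric does not oscillate

**The scheme.** Let $t_i=iT/n$ and $G_n(0)=G_0$. On $[t_i,t_{i+1})$, let $y_n(t)$ be a fixed element of $\mathcal A(t_i,G_n(t_i))$, and solve
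$$\dot G_n=f(\nabla y_n,G_n)$$
at almost every $x$. By Lemma 3, $G_n(\cdot,x)$ belongs to the compact metric space $\mathcal P$ of $v_*$-Lipschitz curves $[0,T]\to K$, with the uniform distance.

**Proposition 8.** *A subsequence of the maps $x\mapsto G_n(\cdot,x)\in\mathcal P$ converges in measure.*

*Proof.* Pass to a subsequence generating a Young measure $(\nu_x)$ on $\mathcal P$. Thus
$$\int\zeta(x,G_n(\cdot,x))\,dx\to\iint\zeta(x,\gamma)\,d\nu_x(\gamma)\,dx\qquad\text{for all }\zeta\in L^1(\Omega;C(\mathcal P)).$$
Let $\nu_{t,x}$ be the law of $\gamma(t)$ under $\nu_x$. Define
$$u(t,x,a)=\int\psi(a,b)\,d\nu_{t,x}(b),\qquad \xi=\nabla_au,\qquad \omega(t,x)=\int u(t,x,a)\,d\nu_{t,x}(a).$$
These functions are uniformly Lipschitz in $t$, and $\omega(0,\cdot)=0$. It suffices to show that $\omega=0$, since then almost every $\nu_x$ is a Dirac mass.

*Step 1: the derivative of the variance.* Put $j_n=\xi(t,x,G_n)\cdot\dot G_n$. Pass to a subsequence with $j_n\to j$ weakly* in $L^\infty((0,T)\times\Omega)$. Since $\psi$ is smooth and symmetric,
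$$\omega(t+\tau,x)-\omega(t,x)=2\int\big[u(t,x,\gamma(t+\tau))-u(t,x,\gamma(t))\big]\,d\nu_x(\gamma)+O(\tau^2).$$
The integral is the weak* limit in $L^\infty(\Omega)$ of
$$u(t,x,G_n(t+\tau,x))-u(t,x,G_n(t,x))=\int_t^{t+\tau}j_n(s,x)\,ds+O(\tau^2).$$
All errors are uniform. Summing over fine partitions gives
$$\partial_t\omega=2j.\tag{7}$$

*Step 2: a centre for $\nu_{t,x}$.* On the convex hull of $K$ in matrix space we have $\det\ge1$. So $N(A)=A/(\det A)^{1/d}$ is a Lipschitz retraction of that hull onto $K$. Put $\bar G(t,x)=N\big(\int b\,d\nu_{t,x}(b)\big)$. For $a\in K$,
$$\mathsf d(a,\bar G)+|\xi(t,x,a)|\le C\int\mathsf d(a,b)\,d\nu_{t,x}(b).\tag{8}$$
Consequently
$$\int\big(\mathsf d(a,\bar G)^2+|\xi(t,x,a)|^2\big)\,d\nu_{t,x}(a)\le C\omega(t,x).\tag{9}$$

Suppose that $\omega(t_0,\cdot)=0$. For $t\ge t_0$, the support of $\nu_{t,x}$ then has diameter at most $2v_*(t-t_0)$. By (8), there is $\tau_*>0$, independent of $t_0$, such that
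$$\big|\{\mathsf d(G_n(t),\bar G(t))>\eta/2\}\big|\to0\qquad\text{for }t\in\mathcal I:=[t_0,t_0+\tau_*]\cap[0,T).\tag{10}$$
We show that $\omega=0$ on $\mathcal I\times\Omega$. Finitely many repetitions then finish the proof.

*Step 3: an estimate at fixed time.* We claim that, for $t\in\mathcal I$ and every weight,
$$\limsup_n\int\phi\,\big[j_n(t)-C\Lambda(\nabla y_n(t))\,\omega(t)\big]\le0.\tag{11}$$
Choose a subsequence, depending on $t$, that realizes the upper limit and along which $y_n(t)\rightharpoonup y$. Suppress $t$ from the notation and split
$$j_n=\xi(G_n)\cdot f(F,G_n)+\xi(G_n)\cdot\big[f(F_n,G_n)-f(F,G_n)\big].$$
The first term converges weakly* to
$$\iint\nabla_1\psi(a,b)\cdot f(F,a)\,d\nu_{t,x}(a)\,d\nu_{t,x}(b).$$
Symmetrizing in $a,b$ and using (2) bounds this by $C\Lambda(F)\omega$.

By (3), the second term is at most $C(e_n+\Lambda(F)|\xi(G_n)|^2)$. The map $y_n(t)$ is a minimizer for the value of $G_n$ at the preceding grid point, and that value is uniformly within $v_*T/n$ of $G_n(t)$. By (10), Lemma 6 applies. Together with (9) it gives
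$$\limsup_n\int\phi\,j_n\le C\int\phi\,\Lambda(F)\,\omega\le C\liminf_n\int\phi\,\Lambda(F_n)\,\omega .$$
The last inequality holds because $\Lambda$ is convex. This proves (11), which no longer refers to the time-dependent subsequence.

*Step 4: Gronwall's inequality.* The integrals in (11) are uniformly bounded above. By Fatou's lemma we may integrate (11) over any subinterval of $\mathcal I$.

In (B) and (C), (7) then gives $\frac d{dt}\int_\Omega\omega\le C\int_\Omega\omega$. Hence $\omega=0$ on $\mathcal I\times\Omega$.

In (A), Lemma 5 lets us assume that $\Lambda(\nabla y_n)\rightharpoonup\bar\Lambda$ in $L^1((0,T)\times\Omega)$. Since $\phi\ge0$ is arbitrary, we obtain
$$\partial_t\omega\le C\bar\Lambda\,\omega\qquad\text{a.e. in }\mathcal I\times\Omega.$$
For almost every $x$, the function $\bar\Lambda(\cdot,x)$ is integrable in time. Gronwall's inequality at each such $x$ gives $\omega(\cdot,x)=0$ on $\mathcal I$. ∎

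## 6. Proof of Theorem 1

Let $G$ be the limit given by Proposition 8. Minimizers need not be unique, so $y_n$ may still oscillate in time. We select the right minimizer by an energy argument.

Put $R^*(s)=\int_0^s\rho$ and $R(r)=\sup_{s\ge0}(rs-R^*(s))$. For tangent vectors $v$ and $X$,
$$R(|v|)+R^*(|X|)\ge X\cdot v,\quad\text{with equality if and only if }v=\Phi(X).\tag{12}$$
For $\hat G\in\mathcal K$ and $y$ of finite energy, define
$$S(t,y,\hat G)=\int_\Omega R^*(|X(\nabla y,\hat G)|)+\langle\dot\ell(t),y\rangle .$$
We have $R^*(|X|)\le v_*|X|\le C\langle\nabla y\rangle^p$. So $S$ is continuous under convergence of $t$, strong convergence of $y$, and convergence in measure of $\hat G$.

**Selection.** By Corollary 7, the set $\{(t,y):y\in\mathcal A(t,G(t))\}$ is compact in $[0,T]\times W^{1,q}$. Hence
$$s(t)=\min\{S(t,y,G(t)):y\in\mathcal A(t,G(t))\}$$
is attained, bounded and lower semicontinuous. The pairs $(t,y)$ attaining it form a Borel set with nonempty sections. By von Neumann's selection theorem, this set contains the graph of a measurable map $t\mapsto y(t)$. This map satisfies assertion 1.

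**Energy inequality.** Between grid points,
$$\frac d{dt}E(t,y_n,G_n)=-\int_\Omega X(\nabla y_n,G_n)\cdot\dot G_n-\langle\dot\ell,y_n\rangle .$$
At grid points the energy does not increase. The equality case of (12) therefore gives
$$m(T,G_n(T))+\int_0^T\!\!\int_\Omega R(|\dot G_n|)+\int_0^TS(t,y_n,G_n)\,dt\le m(0,G_0).$$

We pass to the limit term by term. The first term converges by Corollary 7. The matrices $\frac12G_n^{-1/2}\dot G_nG_n^{-1/2}$ have Euclidean norm $|\dot G_n|$ and converge weakly* to $\frac12G^{-1/2}\dot GG^{-1/2}$. So the second term is lower semicontinuous, by convexity. For the third, Corollary 7 gives $\liminf_nS(t,y_n(t),G_n(t))\ge s(t)$ for each $t<T$, and Fatou's lemma applies. Writing $m(t)=m(t,G(t))$ and $X=X(\nabla y,G)$, we get
$$m(T)-m(0)+\int_0^T\!\!\int_\Omega\big[R(|\dot G|)+R^*(|X|)\big]+\int_0^T\langle\dot\ell,y\rangle\le0.\tag{13}$$

**Chain rule.** By (H1), the functions $r\mapsto E(r,y(t),G(r))$ are Lipschitz, uniformly in $t$. Their infimum $m$ is therefore Lipschitz.

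For almost every $t$, the derivative $m'(t)$ exists and $\dot G(t,x)$ exists for almost every $x$. At such a time, $r\mapsto E(r,y(t),G(r))$ is differentiable at $r=t$, by dominated convergence. It touches $m$ from above there. Hence
$$m'(t)=-\int_\Omega X\cdot\dot G-\langle\dot\ell(t),y(t)\rangle.\tag{14}$$
Inserting (14) into (13) gives
$$\int_0^T\!\!\int_\Omega\big[R(|\dot G|)+R^*(|X|)-X\cdot\dot G\big]\le0 .$$
By (12), $\dot G=\Phi(X)$ almost everywhere, which is assertion 2. Integrating (14) gives assertion 3. ∎

## 7. Proof of Theorem 2

We solve a viscous problem, with Hölder estimates that are independent of the viscosity. All norms of matrices in Steps 1–3 are Euclidean unless stated otherwise.

### Step 1: rescaling

The hypotheses on $W_e$ give
$$\mathbb CU:=D^2W_e(I)U=AU+\kappa(\operatorname{tr}U)I,\qquad AU=2\mu\operatorname{dev}\operatorname{sym}U,\qquad\mu,\kappa>0.$$
Define $\mathcal T\sigma=\nabla u$, where $u\in H_0^1$ solves $\operatorname{div}\mathbb C\nabla u=\operatorname{div}\sigma$. The operator $\mathcal T$ is bounded on $L^2$. It is bounded on $C^\alpha(\overline\Omega)$ by Schauder theory [8, Chapter 5].

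Use the coordinates $G=e^{2z}$, $z\in\mathrm{Sym}_0$. Then $\mathsf d(G,I)=|z|$, and the metric at $z=0$ is Euclidean. With $k=2\mu+h$, substitute $F=I+\varepsilon U$ and $z=\varepsilon w/k$. Define three functions of $(U,w)$:

* $\chi$ is the coordinate vector of $X/\varepsilon$;
* $Y=\frac12(|X|^2/\varepsilon^2-1)$, with the Riemannian norm of $X$;
* $r=\mathbb CU-\varepsilon^{-1}D_FW$.

The quadratic Taylor polynomial of $W$ at $F=I$, $z=0$ is $\frac12\mathbb C(F-I-z):(F-I-z)+\frac h2|z|^2$. So, for fixed $h$ and $\varepsilon\to0$, in $C^2$ on bounded sets,
$$\chi\to\chi_0=AU-w,\qquad Y\to Y_0=\tfrac12(|\chi_0|^2-1),\qquad r\to2\mu w/k .$$

For $v\in C^1([0,t];C^\alpha)$ with $v(0)=0$, set
$$N_t(v)=\sup\Big\{\Big\|\int_0^t\theta(s)\dot v(s)\,ds\Big\|_{C^\alpha}:\ \theta:[0,t]\to[-1,1]\text{ measurable}\Big\}.$$
This quantity is continuous in $t$ and bounds $\sup_{s\le t}\|v(s)\|_{C^\alpha}$. It satisfies $N_t(\mathcal Tv)\le\|\mathcal T\|N_t(v)$. Up to dimensional constants, it is equivalent to
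$$\sup_x\int_0^t|\dot v(s,x)|\,ds+\sup_{x\ne x'}|x-x'|^{-\alpha}\int_0^t|\dot v(s,x)-\dot v(s,x')|\,ds .$$

Put $M=1+\|\mathcal T\|N_T(g)$ and
$$\mathcal B=\{|U|\le2M,\ |w|\le2M|A|+1\}.$$
Given $\delta>0$, we take first $h$ large and then $\varepsilon$ small, so that $r$, $\chi-\chi_0$ and $Y-Y_0$ have norm at most $\delta$ in $C^2(2\mathcal B)$. We take $\delta$ small depending only on $\Omega,\alpha,\mathbb C,g$. In Steps 2 and 3, constants are independent of $\delta,h,\varepsilon,n$.

### Step 2: the viscous problem

Let $\beta$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Consider
$$U=\mathcal T(g+r(U,w)),\qquad\dot w=\lambda\chi(U,w),\qquad\lambda=n\beta(Y(U,w)),\tag{15}$$
with $U(0)=w(0)=0$. Suppose that $(U,w)\in C^1([0,t];C^\alpha)$ is a solution with values in $2\mathcal B$, and that $N_t(U)\le2M$. We claim that its values lie in $\mathcal B$ and that
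$$N_t(w)\le C,\qquad N_t(U)\le M.\tag{16}$$

First, $|U|\le2M$. Also $w:\chi<0$ whenever $|w|\ge2M|A|+1$. So the values lie in $\mathcal B$.

Next, with $b=-D_wY:\chi$,
$$\dot Y=D_UY:\dot U-b\lambda .\tag{17}$$
We have $b=1+2Y+O(\delta)$, so $b\ge\frac12$ wherever $\lambda\ne0$. We may thus replace $b$ in (17) by the Lipschitz function $\max(b,\frac12)$. Then $\frac d{dt}Y_++\frac12\lambda\le C|\dot U|$. Since $Y(0)=-\frac12$, at each $x$ we get
$$\int_0^t\big(|\dot U|+\lambda+|\dot w|\big)\,ds\le C.\tag{18}$$

Let $\Delta$ denote the difference of values at $x$ and $x'$. Put $a(s)=|\dot U(s,x')|+\lambda(s,x')$. As in [4], we differentiate $|\Delta Y|$. Monotonicity of $\beta$ gives $\operatorname{sign}(\Delta Y)\Delta\lambda=|\Delta\lambda|$. Hence (17) and (15) yield
$$\frac d{ds}|\Delta Y|+\tfrac12|\Delta\lambda|\le C|\Delta\dot U|+Ca\,(|\Delta U|+|\Delta w|),$$
$$|\Delta\dot w|\le C|\Delta\lambda|+Ca\,(|\Delta U|+|\Delta w|).$$
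All differences vanish initially. With $Q=\int_0^t|\Delta\dot U|$ and $\varphi(s)=\int_0^s|\Delta\dot w|$, it follows that
$$\varphi(s)\le CQ+C\int_0^sa\,(Q+\varphi).$$
By (18) and Gronwall's inequality, $\varphi(t)\le CQ\le C|x-x'|^\alpha$. Thus $N_t(w)\le C$.

Since $r(0,0)=0$ and $\|r\|_{C^2}\le\delta$, the chain rule now gives $N_t(r(U,w))\le C\delta$. Therefore $N_t(U)\le M-1+C\delta\le M$. This proves (16).

To solve (15), differentiate its first equation:
$$(1-\mathcal TD_Ur)\dot U=\mathcal T(\dot g+\lambda D_wr\,\chi),\qquad\dot w=\lambda\chi .$$
Consider pairs $(U,w)$ with values in the interior of $2\mathcal B$ and $C^\alpha$ norm less than a fixed constant, larger than the bounds above. For such pairs $\|\mathcal TD_Ur\|\le C\delta<\frac12$ as an operator on $C^\alpha$. So this is an ordinary differential equation in $C^\alpha\times C^\alpha$, with a bounded Lipschitz right side for fixed $n,h,\varepsilon$. The Picard–Lindelöf theorem, (16) and continuity of $N_t$ give a solution on $[0,T]$ satisfying (16).

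### Step 3: vanishing viscosity

Let $\Psi(Y)=\int_0^Y\beta\ge0$. By (17),
$$\frac d{dt}\,n\Psi(Y)+\tfrac14\lambda^2\le C|\dot U|^2.\tag{19}$$
In $L^2((0,T)\times\Omega)$ this gives $\|\dot w\|\le C\|\lambda\|\le C\|\dot U\|$. The $L^2$ bound for $\mathcal T$ gives $\|\dot U\|\le C\|\dot g\|+C\delta\|\dot U\|$. So $\dot U$, $\dot w$ and $\lambda$ are bounded in $L^2$, uniformly in $n$.

Bounded subsets of $L^\infty(0,T;C^\alpha)\cap H^1(0,T;L^2)$ are precompact in $C([0,T]\times\overline\Omega)$. Along a subsequence, $(U_n,w_n)\to(U,w)$ uniformly and $\lambda_n\rightharpoonup\lambda$ in $L^2$. By (19), $\int_\Omega\Psi(Y_n(t))\le C/n$. Also, $\lambda_n$ eventually vanishes on each compact subset of $\{Y<0\}$. Hence
$$U=\mathcal T(g+r),\qquad\dot w=\lambda\chi,\qquad\lambda\ge0,\qquad Y\le0,\qquad\lambda Y=0 .$$

Define $y\in\mathrm{id}+H^1_0$ by $\nabla y=I+\varepsilon U$, and put $G=e^{2\varepsilon w/k}$. For small $\varepsilon$, $G$ takes values in $K_0$. The relations above give
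$$\operatorname{div}(D_FW-\varepsilon g)=0,\qquad|X|\le\varepsilon,\qquad X\cdot\dot G=\varepsilon|\dot G|.\tag{20}$$
The first two hold at every time. The energy balance (E) follows from (20) and the chain rule.

### Step 4: global stability

Constants may now depend on $h$ and $K_0$, but not on $\varepsilon$. For $\hat G\in K_0$, write $\hat F=(\hat F\hat G^{-1/2})\hat G^{1/2}$. The lower bound on $W_e$ then gives
$$W(\hat F,\hat G)\ge c\big(\operatorname{dist}^2(\hat F,SO(d))+\mathsf d(\hat G,I)^2\big).\tag{21}$$

Let $(F,G)$ be a value of the solution. It lies within $C\varepsilon$ of $(I,I)$. Write
$$\hat F=F+B,\qquad\hat G=G^{1/2}e^{2D}G^{1/2},\qquad D\in\mathrm{Sym}_0,$$
so that $|D|=\mathsf d(G,\hat G)$. Let $\mathcal R(B,D)$ be $W(\hat F,\hat G)$ minus its first-order Taylor polynomial in $(B,D)$ at zero. We claim that, for $\hat G\in K_0$,
$$\mathcal R\ge c\big(\operatorname{dist}^2(I+B,SO(d))+|D|^2\big)-C\varepsilon\big(|B|^2+|D|^2\big).\tag{22}$$

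Fix a small $s_0>0$, independent of $\varepsilon$. If $|B|+|D|\le s_0$, smoothness shows that $\mathcal R$ differs from $W(I+B,e^{2D})$ by at most $C\varepsilon(|B|^2+|D|^2)$. Then (21) gives (22). If $|B|+|D|>s_0$, we have
$$\mathcal R\ge W(\hat F,\hat G)-C\varepsilon(1+|B|+|D|).$$
Apply (21), noting that its two distances differ from $\operatorname{dist}(I+B,SO(d))$ and $|D|$ by at most $C\varepsilon$. In this region all errors are at most $C\varepsilon(|B|^2+|D|^2)$. This proves (22).

Now take a competitor $(\hat y,\hat G)$ and put $B=\nabla(\hat y-y(t))$. Geometric rigidity [7, Theorem 3.1] gives a constant rotation $O$ with
$$\|I+B-O\|_{L^2}\le C\|\operatorname{dist}(I+B,SO(d))\|_{L^2}.$$
Since $B$ has mean zero, the left side is at least $\|B\|_{L^2}$. So (22) gives $\int\mathcal R\ge0$ for small $\varepsilon$.

The energy difference $E_\varepsilon(t,\hat y,\hat G)-E_\varepsilon(t,y(t),G(t))$ equals $\int\mathcal R$ plus first-order terms. By (20), the term linear in $B$ vanishes, and the term linear in $D$ is at least $-\varepsilon\int|D|$. This is (S). ∎

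**Remark.** These solutions do flow plastically. Suppose $|A\mathcal Tg|>1$ somewhere, that is, the linear elastic stress exceeds the yield stress. If $w\equiv0$ along a sequence $\varepsilon\to0$, then $U\to\mathcal Tg$ uniformly, which contradicts $Y\le0$.
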